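\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\mathbb{Q}_{\ell}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xs}{\mathcal{X}^{\mathrm{sm}}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\pD}{{}^{p}D}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fr}{fr}
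\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}

\title{The Manin--Peyre conjecture for general cubic surfaces over $\F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Manin's conjecture, with Peyre's constant, predicts the number of rational points of bounded height on a Fano variety. We prove it, with equidistribution and a power saving, for every cubic surface over $\F_q(t)$ whose discriminant is non-constant and squarefree, provided that the characteristic is at least $7$ and $q$ exceeds an absolute constant. These surfaces have Picard rank one and are irrational. We show that the cohomology of their spaces of sections stabilizes in a linear range, and we determine the Frobenius trace on the limit by means of the chord and tangent construction.
\end{abstract}

\tableofcontents

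\section{Introduction}

A rational point of a variety over $K=\F_q(t)$ is a section of a family over $C=\PP^1$, so counting points of bounded height amounts to counting $\F_q$-points on moduli spaces of curves. Batyrev's heuristic for Manin's conjecture, as refined by Ellenberg and Venkatesh \cite{EV}, asks two things of these spaces. They should have the expected dimension, and their cohomology should stabilize to a limit on which the trace of Frobenius is Peyre's constant.

Geometric Manin's conjecture addresses the first request. Lehmann, Riedl, and Tanimoto \cite{LRT} showed that in the absence of accumulating maps, the codimension of the non-free curves grows linearly with the degree. Hase-Liu \cite{HL} verified the hypothesis for general hypersurfaces of degree $d\ge5$ in $\PP^n$ with $n\ge4d-6$, and deduced Poincar\'e duality in a linear range. This leaves open what the cohomology in that range is. The circle method counts points without knowing it, but requires many variables (quadratically many in \cite{HL2}).

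Here we carry out the whole heuristic for cubic surfaces, which lie at the opposite end of the Fano range. Throughout, $\F_q$ has characteristic $p\ge7$, and $\X\subset C\times\PP^3$ is defined by a form $F$ of bidegree $(h,3)$ with $h\ge1$. We assume that the discriminant of $F$, a binary form of degree $32h$, is \emph{squarefree}. This is a non-empty Zariski open condition. Write $X$ for the generic fiber, $\Lambda$ for its geometric Picard lattice, and $\Xs$ for the smooth locus of $\X\to C$. A point $x\in X(K)$ has height $q^e$ if $x^*\OO(1)$ has degree $e$.

\begin{defn}
For a place $v$ with residue field $\F_{q_v}$, let $\tau_v=q_v^{-2}\#\Xs_v(\F_{q_v})$. If $v$ is good, let $\lambda_v=\det(1-q_v^{-1}\Fr_v\mid\Lambda)$. For a finite set $S$ containing the bad places, let $L_S^*$ be the value of $(1-qT)L_S(T,\Lambda)$ at $T=1/q$, where $L_S$ is the Artin $L$-function without the factors at $S$. The \emph{Tamagawa constant} is
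\[
\tau=L_S^*\prod_{v\notin S}\lambda_v\tau_v\prod_{v\in S}\tau_v .
\]
\end{defn}

We will see that Galois acts on $\Lambda$ through all of $W=W(E_6)$. So the remaining factors in Peyre's constant equal one, and the prediction of \cite{FMT,Peyre} takes the following form.

\begin{conjecture}[Manin, Peyre]
The number of points of $X(K)$ of height $q^e$ is asymptotic to $\tau q^{e-h+2}$.
\end{conjecture}

We prove this for large $q$, together with its refinement to congruence classes.

\begin{thm}\label{thm:main}
There are absolute constants $q_0$ and $\delta>0$ with the following property. If $q\ge q_0$, then for every effective divisor $D$ on $C$ and every $z\in\Xs(\OO_D)$,
\[
\#\{x\in X(K)\text{ of height }q^e:\ x\equiv z\bmod D\}=\frac{\tau\,q^{e-h+2}}{\#\Xs(\OO_D)}+O_{F,D}\bigl(q^{(1-\delta)e}\bigr).
\]
\end{thm}

The field is fixed as $e\to\infty$, and $q_0$ does not depend on $F$ or $h$. Since $\tau>0$, we obtain at once:

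\begin{cor}
For $q\ge q_0$, the set $X(K)$ is equidistributed in the adelic points of $X$ for the Tamagawa measure. The height zeta function extends meromorphically to $\Re s>1-\delta$, and its only poles there are simple poles at $q^s=q$.
\end{cor}

\begin{rem}
We know of no published asymptotic formula for a smooth cubic surface over a global field. Glas and Hochfilzer \cite{GH} proved the upper bound $B^{4/3+\epsilon}$ over function fields, and approximate linear growth for del Pezzo fibrations is studied in \cite{LG}. The lower bounds of \cite{FLS} require a conic bundle. For quartic del Pezzo surfaces over function fields, see \cite{DLTT,Tan}. Over $\mathbb{C}$, components of spaces of sections are studied in \cite{LT}, and Beraldo \cite{Ber} determined the stable homotopy type of the space of spheres in a rationally connected variety by analytic methods.
\end{rem}

We now describe the four steps of the proof. Geometric statements are made over an arbitrary algebraically closed field $k\supset\F_q$. Let $M(e)$ be the space of sections of degree $e$, and let $M_z(e)$ be the subspace of those congruent to $z$ modulo $D$. Its expected dimension is
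\[
N=N(e)=e-h+2-2\deg D .
\]
Let $b(x)$ be the smaller degree in the splitting of $T_x=x^*T_{\X/C}$, and call $x$ \emph{balanced} if $b(x)\ge e/12$. The first step is an analogue in characteristic $p$ of the codimension estimate of \cite{HL,LRT}.

\begin{prop}\label{prop:dim}
For $e\ge2$, the unbalanced locus in $M(e)$ has dimension at most $11e/12+2$.
\end{prop}

Its proof is in Section \ref{sec:dim}. Fix a prime $\ell\ne p$. For a space $V$ of expected dimension $n$, put $\sH_j(V)=H_c^{2n-j}(V,\Ql(n))$.

\begin{prop}\label{prop:stab}
Suppose that $D$ contains the bad places, and contains with multiplicity one a good place $r$ such that $z(r)$ is not an Eckardt point. Then gluing a conic at $r$ defines a map $\sigma\colon\sH_j(M_z(e))\to\sH_j(M_z(e+2))$. It is bijective for $j\ge0$ and $e\ge A(j+\deg D)$, where $A$ is an absolute constant.
\end{prop}

This is shown in Section \ref{sec:stab}, after some local geometry in Section \ref{sec:local}.

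Stability says nothing about the value of the constant. To find it, we allow base points. Let $Z(e)$ be the projective scheme of \emph{quasi-sections}, that is, non-zero quadruples $x$ of binary forms of degree $e$ with $F(x)=0$, up to scalars. Let $\overline{Y}_z(e)$ be the normalization of the closure of $M_z(e)$ in $Z(e)$, and let $Y_z(e)$ be its open subset with no base point on $D$. We write $H_j(V)=H_c^{-j}(V,\omega_V)$ for \'etale homology, where $\omega_V$ is the dualizing complex.

\begin{prop}\label{prop:chord}
Suppose that $D$ contains the bad places. Then, compatibly with Frobenius when $D$ and $z$ are defined over a finite field,
\[
\varinjlim_e H_j(Y_z(e))\cong\textstyle\bigwedge^j\bigl(H^1_c(C\setminus D,\Lambda\otimes\Ql)(1)\bigr).
\]
\end{prop}

The transition maps are defined in Section \ref{sec:local}, and the proof is in Section \ref{sec:chord}. This proposition plays the part that contractibility of spaces of rational maps plays in the work of Gaitsgory and Lurie \cite{GL}. Its source is Manin's observation \cite{Manin} that chords and tangents make the classes of points on a cubic surface into a Moufang loop of exponent six. We show that the same relations hold on higher homology. The alternating trace on the right side is $L_D^*$, and sieving out the base points in Section \ref{sec:euler} supplies the rest of the Euler product.

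\begin{prop}\label{prop:euler}
Let $D$ and $z$ be defined over $\F_q$. Suppose that $D$ contains the bad places, and contains with multiplicity one a good place whose fiber is split and has no Eckardt points. Then there are absolute constants $B,\eta>0$ with
\[
q^{-N}\#M_z(e)(\F_q)=L_D^*\prod_{v\notin D}\lambda_v\tau_v+O_{F,D}\bigl(B^eq^{-\eta e}\bigr).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All fibers of a reduction map $\Xs(\OO_{D'})\to\Xs(\OO_D)$ have the same size, so we may enlarge $D$. By Lemma \ref{lem:basic} and Chebotarev's theorem, we can arrange the hypotheses of Proposition \ref{prop:euler}. Now use $\#\Xs(\OO_D)=q^{2\deg D}\prod_{v\in D}\tau_v$, and take $\delta=\eta/2$ and $q_0\ge B^{2/\eta}$.
\end{proof}

\begin{rem}
We have not computed $q_0$, and the method does not reach small $q$. It also does not apply to surfaces with a rational line, for which Proposition \ref{prop:dim} is false.
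\end{rem}

\section{Dimension of the locus of unbalanced sections}\label{sec:dim}

This section proves Proposition \ref{prop:dim}, after recording some basic facts. Let $J_D$ be the variety of sections of $\Xs$ over $D$, which we call \emph{jets}. It is smooth and irreducible of dimension $2\deg D$, and $M(e)\to J_D$ is smooth wherever $b(x)\ge\deg D$. Write $x\circ y$ for the third point of the surface on the line through $x$ and $y$. Implied constants are absolute unless indicated.

\begin{lem}\label{lem:basic}
(i) The threefold $\X$ is smooth, each bad fiber has a single node, and every section lies in $\Xs$. The geometric monodromy group on $\Lambda$ is $W$. Consequently no line of $X$ is defined over $k(t)$, no point of $X(k(t))$ lies on a line, and $X$ has no Eckardt point.

(ii) Every jet is the jet of a section $x$ with $b(x)$ arbitrarily large.
\end{lem}

\begin{proof}
(i) The first sentence holds because $C$ meets the discriminant hypersurface transversally at smooth points. Since $p\nmid\#W$, the monodromy is tame, so the monodromy group is constant on the irreducible family of forms with squarefree discriminant. For the pullback of a general pencil along a general map of degree $h$, it is the group of the universal cubic surface. That group is $W$, because marked cubic surfaces form an irreducible family. Now $W$ is transitive on lines and on tritangent planes, whereas at most three lines pass through a point and at most two Eckardt points lie on a line.

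(ii) A section exists by Tsen's theorem. Attaching very free curves in general fibers and smoothing raises $b$ arbitrarily while keeping a given jet \cite[II.7]{Kollar}. So the jets of sections fill a dense open subset of $J_D$. As $y\mapsto y\circ z$ is a birational involution of $J_D$, any $z$ is the jet of $x_1\circ x_2$ for two sections $x_1,x_2$.
\end{proof}

The next argument is a finite order version of the algebraicity criterion of Bogomolov--McQuillan and Bost \cite{BM,Bost}. It uses jets of order six, and so works for $p\ge7$.

\begin{proof}[Proof of Proposition \ref{prop:dim}]
Suppose that $V\subset M(e)$ is a smooth irreducible subvariety of unbalanced sections with $\dim V>11e/12+2$.

We use the Semple tower \cite{Dem}. Put $\X_0=\Xs$ and $\mathcal{V}_0=T_{\X/C}$. Let $\X_{j+1}$ be the bundle of lines in $\mathcal{V}_j$, and let $\mathcal{V}_{j+1}\subset T_{\X_{j+1}/C}$ consist of the vectors that project into the tautological line. If a section $x_j$ of $\X_j$ has $x_j^*\mathcal{V}_j=\OO(a_j)\oplus\OO(b_j)$ with $a_j>b_j$, the first summand defines a lift $x_{j+1}$. The bundle $x_{j+1}^*\mathcal{V}_{j+1}$ is an extension of $\OO(a_j)$ by $\OO(b_j-a_j)$, so it has degree $b_j$.

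Let $x=x_0\in V$ be general, and put $\Xi=T_xV\cap H^0(\OO(a_0))$. Then $\dim\Xi>5e/6+1$, so $a_0>5e/6>b_0$. Suppose that $x_j$ has been defined on a dense open subset of $V$, that $b_{j-1}<e/12$, and that $\Xi$ moves $x_{j-1}$ along $\OO(a_{j-1})$. Then $\Xi$ injects into $H^0(x_j^*\mathcal{V}_j)$. This bundle has Euler characteristic less than $\dim\Xi$, so $b_j\le-2$. Hence $\Xi\subset H^0(\OO(a_j))$, the degree $a_j$ exceeds $5e/6$, and $\OO(a_j)\to\OO(a_{j-1})$ is non-zero. So the construction continues, and $x_6$ is a regular jet at the generic point of $C$. Since $p\ge7$, Taylor's formula turns it into a curvilinear subscheme $S\subset X_{k(t)}$ of length $7$.

Let $E_0$ be the trivial bundle on $C$ of forms of degree $d$ on $\PP^3$. For $s\le7$, let $E_s$ be the subbundle of forms vanishing to order at least $s$ on $S$. Differentiating successively along the tautological lines gives injections
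\[
E_s/E_{s+1}\hookrightarrow\OO(de-a_0-\dots-a_{s-1}).
\]
If $E_0/E_7$ had rank at least $2d+2$, then some $E_0/E_s$ would have rank exactly $2d+2$. Being globally generated, it would satisfy
\[
0\le\deg(E_0/E_s)\le(2d+2)de-\frac{5e}{6}\binom{2d+2}{2},
\]
which is false for $d=1,2$. So $S$ imposes at most three conditions on planes and at most five on quadrics. Thus $S$ lies on a conic in a plane $\Pi$, both defined over $k(t)$. By B\'ezout's theorem, this conic shares a component with the cubic $X\cap\Pi$. The cubic is therefore reducible over $k(t)$ and contains a line defined over $k(t)$, contrary to Lemma \ref{lem:basic}.
\end{proof}

\section{Local geometry of spaces of quasi-sections}\label{sec:local}

Here we describe $\overline{Y}_z(e)$ near its boundary. From now on $D$ contains the bad places and $e$ is large compared to $\deg D$, so every component of $M_z(e)$ is generically balanced of dimension $N$.

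Write a quasi-section as $x=gx'$, where $x'$ is a section, called its \emph{primitive part}. The zeros of $g$ are its \emph{base points}. Put $\fr(x)=b(x')-\deg g$.

This function is lower semicontinuous. To see this, consider a family over a trait. After dividing by a form, we may assume that its generic member $x''$ is a section. Let $m=\deg g$ at the special point, and twist the complex $\OO\to\OO(e)^4\to\OO(3e+h)$, placed in degrees $-1,0,1$, by $-b(x')-m-1$. Its first hypercohomology has dimension $2m$ at the special point. So it has dimension at most $2m$ at the generic point, which gives $b(x'')\ge b(x')-m$.

Let $\Gamma\to C$ be the smooth cover of degree $27$ parametrizing lines, and let $\tC$ be its Galois closure. Both are connected. A point of $\tC$ over a good place identifies the Picard group of the fiber with $\Lambda$. Let $\Omega$ be the form of degree $9$ on $\X$ cutting out the lines. Then $\Omega(x)\ne0$ for every quasi-section. So
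\[
\tZ=\{(x,R)\in Z(e)\times\Sym\Gamma:\ R\text{ lies over }\operatorname{div}\Omega(x)\}
\]
is finite over both factors. Intersecting a section with the universal line lifts $M(e)$ to $\tZ$, and by normality the lift extends to $\overline{Y}_z(e)$. We call $R$ the \emph{root divisor}.

\subsection*{Charts}

We use the finite dimensional models of Drinfeld \cite{Dri}. Let $x=gx'$, and let $v$ be a place with local coordinate $t$. Choose coordinates with $\partial_0F(x')\neq0$ at $v$. Let $G$ be $t^n$, or in Section \ref{sec:stab} also $t^n\Omega$, where $n\ge\max(1,\ord_vD)$. On an \'etale neighborhood $\mathcal{U}$ of $x$, the divisors of $\partial_0F(x)$ and $G(x)$ have open and closed parts $P_1$ and $P_2$ that specialize to their parts at $v$. Put $P=2P_1+P_2$.

Let $\Y_v$ be the stack parametrizing divisors $P_1,P_2$ of these degrees, a line bundle on $P$, sections $x_1,x_2,x_3$ of it over $P$, and a section $x_0$ over $P_1+P_2$, subject to
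\[
\partial_0F(x)|_{P_1}=0,\qquad G(x)|_{P_2}=0,\qquad F(x)|_P=0 .
\]
The last equation makes sense because of the first. Take such charts at a finite set of places containing the base points. Write $\Y=\prod\Y_v$, and use $P_1,P_2,P$ also for the sums over these places.

\begin{lem}\label{lem:chart}
There is a coherent sheaf $\mathcal{T}$ on $C$ such that, locally at $x$, the space $\mathcal{U}$ is cut out by $h^1(\mathcal{T})$ equations in a space smooth of relative dimension $h^0(\mathcal{T})$ over $\Y$. The number $\chi(\mathcal{T})-e$ depends only on $h$ and the degrees of $P_1,P_2$. If $b(x')\ge\deg P$, then $\mathcal{U}\to\Y$ is smooth at $x$.
\end{lem}

\begin{proof}
We lift $x$ across a small extension with ideal $I$, given a lift of its image in $\Y$. Away from $P$, local lifts exist by smoothness. Near $P$, any lift with the prescribed residues has $F(x)\in I\cdot\OO(-P)$. As $\partial_0F(x)$ generates the ideal of $P_1$, we can remove this error by changing $x_0$ by an element of $I\cdot\OO(-P_1-P_2)$. So local lifts exist, and they form a torsor under
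\[
\mathcal{T}=\ker\bigl(\OO(e)(-P_1-P_2)\oplus\OO(e)(-P)^3\xrightarrow{\ dF\ }\OO(3e+h)(-P)\bigr)\big/\,\OO(-P)x ,
\]
where $dF$ is surjective. This gives the first two claims. Modulo torsion, $\mathcal{T}$ has rank two and contains $T_{x'}(-P)$, which gives the third.
\end{proof}

By Lemma \ref{lem:basic}(ii), we may replace $x'$ by a section with arbitrarily large $b$ without changing the image in $\Y$. So \emph{statements about $\Y$ at such a point can be checked on quasi-sections with $\fr$ arbitrarily large}. We replace $\Y_v$ by the open substack formed by the images of such quasi-sections. The locus in $\Y_v$ with no base point and with the prescribed jet is then smooth. Let $\B_v$ be the normalization of its closure, and call its points \emph{branches}.

\subsection*{Teeth}

A point of $Y_z(e)$ is a limit of sections. The corresponding stable map consists of $x'$ and, at each base point $v$, a connected vertical tree of degree $\ord_vg$ through $x'(v)$. If the tree has class $\beta$, then a line $L\subset\X_v$ occurs in the root divisor with multiplicity $\beta\cdot L+\ord_vx'^*L$.

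In particular, a simple base point outside $D$ is a zero of $\Omega(x')$. Consider all quasi-sections whose simple base points outside a fixed finite set have this property. For given $x'$, at most $(\deg g)/2$ base points can move. Fix a small absolute constant $\varepsilon>0$, and call $x$ \emph{good} if $x'$ is balanced and $\deg g\le\varepsilon e$. Among these quasi-sections, Proposition \ref{prop:dim} gives
\begin{equation}\label{eq:bad}
\dim\{\deg g\ge m\}\le e-m/2+O(1),\qquad\dim\{\text{not good}\}\le(1-\varepsilon/2)e+O(1).
\end{equation}

Call a tree $f$ \emph{unobstructed} if $H^1(f^*T_{\X_v})=0$. This holds for reduced conics, for trees of free curves, and for trees of degree at most three through a point off the lines. If $\fr(x)$ is large and all trees are unobstructed, the space of stable maps is smooth over the stack of nodal curves. It is then normal and maps to $Y_z(e)$. So an unobstructed tree determines a branch, which does not change when the tree moves in a connected family of unobstructed trees through $x'(v)$. If the tree is a smooth conic, the map to $Y_z(e)$ is quasi-finite and birational, so \emph{$\B_v$ is smooth at a smooth conic}.

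The nef classes of degree two or three are the conics $Q$, the twisted cubics $\theta$, and the hyperplane class. The trees of such a class through a general point form a connected family. Indeed, they are parametrized respectively by a point, by a pencil of lines in $\PP^2$, and birationally by the ramification curve of the projection from the point, which is a smooth quartic. So at a generic section there is exactly one branch of such a class $\beta$. By normality we get finite morphisms
\[
\kappa_\beta\colon\overline{Y}_z(e)\times\tC\longrightarrow\overline{Y}_z(e+\deg\beta),
\]
which \emph{add a tooth}. They commute with one another, preserve primitive parts, and add $\sum_L(\beta\cdot L)[L]$ to the root divisor. At a generic section, adding several teeth at one place gives the branch of the corresponding bouquet of free curves.

Let $\tC^\circ$ be the preimage of $C\setminus D$. It is connected, so adding a conic at a point of $\tC^\circ$ induces a single map $\kappa_Q$ on $H_*(Y_z)$, and similarly for $\kappa_\theta$. We have $\kappa_\theta^2=\kappa_Q^3$. Indeed, the anticanonical class of the toric sextic del Pezzo surface is a sum of two twisted cubics and also of three conics. The maps from $\PP^1$ in this class through a general point form an irreducible family, because the unpointed family is irreducible and the torus acts simply transitively on the point. The limit in Proposition \ref{prop:chord} is taken along these maps, and we denote it by $\bH_*(z)$. It can be computed along $\kappa_Q$ alone, in either parity.

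\begin{lem}\label{lem:depth}
Choose a branch over $x\in Z(e)$ at each base point and each point of $D$. Suppose that the branches outside a set $S\supset D$ are smooth conics, and put $s=\deg D+\sum_{v\in S}\ord_vg$. If $e/s$ is large enough, then exactly one point of $\overline{Y}_z(e)$ lies over $x$ and has these branches. Near this point, $\omega\in\pD^{\le-N+O(s)}$.
\end{lem}

\begin{proof}
Let $Y'=\mathcal{U}\times_{\Y}\prod\B_v$. On any variety, $\omega$ lies in $\pD^{\le0}$. The conic factors are smooth, and the other factors have an atlas of total dimension $O(s)$. Cutting by one equation raises the perverse degree of $\omega$ by at most one. Moreover $\chi(\mathcal{T})+\sum\dim\B_v=N$, as one sees at a point where $\mathcal{U}\to\Y$ is smooth. So Lemma \ref{lem:chart} gives $\omega_{Y'}\in\pD^{\le-N+O(s)}$.

At a good point of $Y'$, we may omit the charts outside $S$ that contain no base point. The remaining ones have $\deg P=O(s+\varepsilon e)$. By Lemma \ref{lem:chart}, $Y'$ is normal there and sections are dense in it. By \eqref{eq:bad}, the other points lie in a closed set of dimension at most $N-\varepsilon e/3$. By the bound on $\omega$, the local cohomology sheaves of $\Ql$ along this set vanish in degrees $0$ and $1$. So $Y'$ is geometrically unibranch with sections dense. Its normalization is a universal homeomorphism, and is \'etale over $\overline{Y}_z(e)$.
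\end{proof}

\begin{lem}\label{lem:unique}
(i) Two points of $\bigsqcup_eY_z(e)$ with the same primitive part become equal after adding conics and twisted cubics to each, at their base points and at general places. If they have the same image in $\tZ$, the same teeth may be used for both.

(ii) If $z$ lies on no line of a fiber over $D$, the same holds for $\overline{Y}_z$, and every section of $\X$ is the primitive part of a point of some $\overline{Y}_z(e)$.
\end{lem}

\begin{proof}
By adding many conics at general places and applying Lemma \ref{lem:depth}, we reduce to statements about branches at a single place $v$. Put $n=\ord_vD$.

Over $k[[t]]$, the family $\X$ is the blow-up of $\PP^2$ along a regular curve $\Spec R$ that is finite of degree six. At a bad place, choose the blow-down so that the vanishing root is a difference of two exceptional classes; then one component of the curve is ramified. Let $\theta$ be the class of a line, let $\mathbf{p}\in R^3$ give the center, and let $\varphi$ be the system of cubics through it.

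A branch contains a family $x$ over $k[[\pi]]$ whose generic member is a section. Its image in $\PP^2$ is given by $u\in k[[\pi,t]]^3$ without common factor. It meets the center along a divisor with equation $\xi\in R[[\pi]]$, and $x=\varphi(u)/\mathrm{Nm}\,\xi$ up to a unit. Modulo $\pi$, we may assume that $u=t^\mu u'$, where $u'$ represents $x'$, and that the components of $\xi$ are powers of fixed uniformizers, with exponents $d_i$. The \emph{type} $(\mu,(d_i))$ is determined by the image in $\tZ$. A tooth $\theta$ raises $\mu$ by one. A conic $\theta-E_i$ raises both $\mu$ and $d_i$ by one. So it suffices to show that there is at most one branch of a given type with $\mu\ge n+\sum d_i$.

If $n>0$, enlarge $R$ by a factor $k[[t]]$ on which $\xi=t^n$ and $\mathbf{p}$ lifts $z$; this factor is omitted from the denominator of $x$. Put $\Delta=\mathrm{Nm}\,\xi$. The conditions on $u$ now say that $u$ is proportional to $\mathbf{p}$ modulo $\xi$, and they are linear. By the inequality on $\mu$, we have $u=\Delta w_0+u_0$, where $u_0\equiv0\bmod\pi$ and $w_0\in k[[t]]^3$ depends only on $x'$ and the type.

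The germs $\Delta w_0+\lambda u_0$ form a family over the domain $k[\lambda][[\pi]]$ that is constant modulo $\pi$. So it lies in our branch. For large $a$, its member $\lambda=\pi^a$ is generically free of base points, and we replace $u$ by it. After inverting $\pi$, the divisor of $\xi$ avoids the ramification point and maps isomorphically onto that of $\Delta$. So for large $a$, Lagrange interpolation gives
\[
u=\operatorname{Tr}\bigl(c\,\mathbf{p}\,\Delta/\xi\bigr)+\Delta w,\qquad c\in\pi R[[\pi]],\quad w\equiv w_0\bmod\pi .
\]
The triples $(\xi,c,w)$ with the given reduction modulo $\pi$ form an affine space. The line joining two of them is again a family over $k[\lambda][[\pi]]$ that is constant modulo $\pi$. So the two branches coincide.

For existence in (ii), let $u_1$ represent a lift of $z$. Take $u=\pi u_1+t^nu'$, and divide $\varphi(u)$ by the greatest common divisor of its entries. The generic member has jet $z$, and the special member has primitive part $x'$.
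\end{proof}

The last lemma is a local form of the movable bend-and-break of \cite{LT}. It uses the following case of \cite[Theorem 1.5]{BLRT}, due to Testa in characteristic zero. On a smooth cubic surface in characteristic $p\ge3$, for an ample class $\beta$, there is a unique component of $\overline{M}_{0,0}(\beta)$ whose general member has irreducible domain, and that member is free.

\begin{lem}\label{lem:mbb}
Let $w\in\tC^\circ$, and let $y\in Y_z(e)$ have its only base point at $w$ and have $\fr$ sufficiently large. If each line of $\X_w$ has multiplicity at least $243$ in the root divisor, then $y$ is in the image of $\kappa_Q(\cdot,w)$ for every conic class $Q$.
\end{lem}

\begin{proof}
Write $d_L$ for the multiplicity of $L$. We first claim that if all $d_L$ are positive and a line $L_1$ is given, then $y$ is in the image of some $\kappa_\beta(\cdot,w)$ with $\beta\cdot L_1\ge1$. These images are closed, so we may replace $y$ by a generization.

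All generizations of $y$ have large $\fr$, so conditions on their jets have the expected codimension. Hence a base point of order $m$ at $w$ has codimension at least $m$. Requiring $x'(w)$ to lie on a line adds one, and so does any further base point. Each condition $d_L\ge1$ is given by one equation.

Choose $L_2$ disjoint from $L_1$, and let $y'$ be a generic point of $\{d_{L_1},d_{L_2}\ge1\}$ specializing to $y$. It has codimension at most two and has a base point at $w$. So its tree is either a conic through a general point, or a line $L$ that $x'$ meets transversally at a general point. Either way the tree has positive intersection with $L_1$.

In the second case, choose $L_3$ disjoint from $L$ and $L_1$. Pass to a generic point of $\{d_{L_3}\ge1\}$ in the closure of $y'$, still specializing to $y$. It has codimension three. Its tree contains $L$ and meets $L_3$. So the tree is either $L+L'$ with $L'\ne L,L_1$, or has degree three and is attached at a general point. Again it has positive intersection with $L_1$.

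In every case we have reached an unobstructed tree of nef class $\beta$, which deforms to a general tooth. This proves the claim.

Apply the claim three times for each of the $27$ lines. This is possible because each tooth lowers each $d_L$ by at most three. We find that $y$ is obtained by adding $81$ teeth at $w$, whose total class $\beta$ has $\beta\cdot L\ge3$ for all $L$. By closedness we may assume that they are added to a generic section $x'$. Then $y$ is the branch of a bouquet of free curves through the generic point $x'(w)$ of $\X_w$.

Both $\beta$ and $\beta-Q$ are ample. By the theorem quoted above, the pointed trees $(f,o)$ of class $\beta$ with $H^1(f^*T_{\X_w}(-o))=0$ form an irreducible space, smooth over $\X_w$. The components of its geometric generic fiber are conjugate. One of them, and hence each of them, contains a bouquet of two free curves of classes $Q$ and $\beta-Q$. Smoothing the second curve into $x'$ finishes the proof.
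\end{proof}

\section{From Artin vanishing to homological stability}\label{sec:stab}

We turn to Proposition \ref{prop:stab}. The gluing maps are algebraic versions of those in \cite{Segal,CJS}. We write $M(e)$ for $M_z(e)$ in this section.

Lift $r$ to $\tC$. Since $z(r)$ is not an Eckardt point, it lies on a smooth conic, say of class $Q$. For $v\in\tC$ near $r$, let $A_v$ be the variety of parametrized smooth conics of class $Q$ in $\X_v$. Evaluation at $0$ maps $A_v$ onto the complement $U_v$ of ten lines, with fibers $\A^1\times\mathbb{G}_m$. Put $\mathcal{P}_v(e)=M(e)\times_{\X_v}A_v$.

We use the following form of specialization. Suppose that $S'\to S$ is smooth, and that a family over $S'$ is pulled back from $S$ over an open set that is dense in every fiber. Then its sheaves of compactly supported cohomology map canonically to the corresponding pullbacks over all of $S'$. This is because a sheaf pulled back from $S$ is the direct image of its restriction to such an open set.

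Consider the curves $(t-v)s=a$ in $\PP^1\times\PP^1$. For $a=0$ such a curve is $C$ with a tail at $v$. Take their maps to $\X$ over $C$ of bidegree $(e,2)$, with tail in $A_v$ when $a=0$. Put $a=\epsilon(v-r)$, impose the value $z(r)$ at the point $(t,s)=(r,-\epsilon)$, and impose the rest of $z$ as usual. The fiber of this family is $M(e+2)$ for $a\ne0$, and it is $\mathcal{P}_v(e)$ for $\epsilon=0$, including at $v=r$. The family maps to $\tZ$, by sending $x'(t)+y_1s+y_2s^2$ to
\begin{equation}\label{eq:tail}
(t-v)^2x'+a(t-v)y_1+a^2y_2
\end{equation}
together with its intersection with the universal line.

Enlarge $k$ so that it contains a geometric generic point $w$ of $\tC$ specializing to $r$. The top class of a fiber of $A_r$ gives a map $\sH_j(M(e))\to\sH_j(\mathcal{P}_r(e))$. Following it by specialization to $a\ne0$ defines $\sigma$, and following it by specialization to $v=w$ defines a map $\iota$. Specialization from $(w,0)$ to $a\neq0$ defines a map $\gamma$. With $\mathrm{pr}$ the trace map, we have
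\[
\sH_j(M(e))\xrightarrow{\ \iota\ }\sH_j(\mathcal{P}_w(e))\xrightarrow{\ \gamma\ }\sH_j(M(e+2)),\qquad\gamma\iota=\sigma,\qquad\mathrm{pr}\circ\iota=1 .
\]
Restricting the family to the curve $v-r=\epsilon$ realizes $\sigma$ as a morphism of complexes on $\tZ$. It can be tensored with any complex pulled back from jets at $w$. In particular, $\sigma$ acts on $\sH_*(\mathcal{P}_w)$ and commutes with $\mathrm{pr}$. It commutes with $\gamma$, as one sees from the family with one tail near $r$ and one at $w$.

It also commutes with $\iota$. For this, put the tail at $v'$ and take $a=\epsilon(v'-r)(v'-v)$. Both $t=r$ and $t=v$ then extend to sections of the family of curves. Impose $z(r)$ on the first, and take the fiber product with $A_v$ along the second. Specialization from $v'=r$, $\epsilon=0$ makes $\sigma$ a morphism of sheaves in the variable $v$. So it commutes with specialization from $v=r$ to $v=w$.

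\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $\mathsf{R}_j(e)$ be the relative groups of $\sigma$, so that we have exact sequences
\[
\sH_j(M(e))\to\sH_j(M(e+2))\to\mathsf{R}_j(e)\to\sH_{j-1}(M(e)).
\]
Define $\mathsf{R}_j^{\mathcal{P}}(e)$ in the same way for $\mathcal{P}_w$. We prove by induction on $i\ge-1$, for all $k$, $D$, and $z$ at once, that
\[
\mathsf{R}_j(e)=0\quad\text{for }j\le i\text{ and }e\ge A_1(i+1)+A_0\deg D,
\]
where $A_1\gg A_0\gg1$ are absolute. The case $i=-1$ says that $M(e)$ has the expected dimension. Now let $i\ge0$ and $e\ge A_1(i+1)+A_0\deg D-4$.

Say that a complex $\mathcal{A}$ on the space of jets of length $n$ at $w$ has \emph{gain} $c$ if $2\operatorname{codim}\operatorname{supp}\mathcal{H}^s(\mathcal{A})-s\ge c$ for all $s$. The fibers of $M$ over this space are of the form $M_{z'}$, with divisor $D+nw$. So the Leray spectral sequence gives:
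\begin{quote}
$(*)$ If the relative groups of all these fibers vanish in degrees $\le i-c$, then those of $\sigma\otimes\mathcal{A}$ vanish in degrees $\le i$.
\end{quote}

The main point is that $\gamma\colon\mathsf{R}_i^{\mathcal{P}}(e)\to\mathsf{R}_i(e+2)$ is surjective. Work in degree $e+4$, and put $N=N(e+4)$. The family with two tails gives a cone of $\sigma$ on $\tZ\times\A^1$, where the coordinate on $\A^1$ smooths the tail at $w$. Let $\mathcal{C}$ be its complex of vanishing cycles. We must show that $H^{2N-j}(\tZ,\mathcal{C})=0$ for $j\le i$. The complex $\mathcal{C}$ has cohomology sheaves in degrees at most $8$ and support of dimension at most $N$, so it lies in $\pD^{\le N+8}$.

\emph{Step 1: forcing a base point.} Let $\Sigma\subset\tZ$ be the locus where all lines of $\X_w$ have multiplicity at least $243$. We reach it by imposing one more point $L$ on the root divisor $27\cdot243$ times. Each time, the complement is finite over a symmetric power of $\Gamma\setminus\{L\}$, so it is affine. Put $u=8+27\cdot243$, and let $\mathcal{K}$ be the direct image on $Z(e+4)$ of the $!$-restriction of $\mathcal{C}$ to $\Sigma$. By Artin's vanishing theorem \cite[4.1]{BBD}, we have $\mathcal{K}\in\pD^{\le N+u}$, and the cone of $R\Gamma(\mathcal{K})\to R\Gamma(\mathcal{C})$ lies in degrees at most $N+u$. So we may replace $\mathcal{C}$ by $\mathcal{K}$. We may also ignore any part of its support of dimension less than $N-i-u-1$.

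\emph{Step 2: separating the two places.} Stratify $Z(e+4)$ by $m=\ord_wg$, by $\rho=\ord_w\Omega(x')$, and by the first partial derivative of $F$ that is non-zero at $x'(w)$. Each stratum lies in one chart $\varpi\colon\mathcal{U}\to\Y_w$ with $G=t^3\Omega$, where $t$ vanishes at $w$. On the stratum, $\varpi$ factors through the jet of $x'$ of some length $n=O(m+\rho+1)$.

The constructions at $w$ depend only on the image in $\Y_w$. This applies to the absence of base points in $P$, to the part of the root divisor over $P$, to $\Sigma$, and by \eqref{eq:tail} to the family with a tail at $w$. Starting from the constant sheaf of that family over $\Y_w$, take the direct image with compact support, then vanishing cycles, then the $!$-restriction to $\Sigma$, and finally forget the root divisor. Call the resulting complex $\mathcal{A}$.

The construction of $\sigma$ makes sense for quasi-sections with base points in $P$, and commutes with base change on $\Y_w$. Let $\mathcal{N}$ be its cone on $\mathcal{U}$. Near a good point with $\rho\le\varepsilon e$, add charts at $D$ and at the other base points. By Lemma \ref{lem:chart}, the map to the product of all charts is smooth. Both terms of $\mathcal{N}$ are pulled back from the added factors. So $\mathcal{N}$ is universally locally acyclic over $\Y_w$, and tensoring with it commutes with the operations above. Near such points we therefore have
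\begin{equation}\label{eq:product}
\mathcal{K}\cong\mathcal{N}\otimes\varpi^*\mathcal{A}.
\end{equation}
On the stratum, $\mathcal{N}$ is the cone of $\sigma$ from $M(e+2-m)$ to $M(e+4-m)$.

By \eqref{eq:bad}, we may ignore the points of the support that are not good. At most three lines pass through a point, so the condition on $\rho$ has codimension at least $\rho/3$ among jets. Hence we may also ignore the points with $\rho>\varepsilon e$, and then the strata with $m+\rho/3>i+u+1$. On each remaining stratum we may use the right side of \eqref{eq:product} everywhere, since the unbalanced sections have codimension much larger than $i+n$.

\emph{Step 3: the gain.} Regard $\mathcal{A}$ as a complex on the jets in the stratum, extended by zero. We claim that $\mathcal{A}[2m]$ has gain
\[
c=\max(1,\lceil m+\rho/3\rceil-u).
\]
This can be checked at points $t^mx'$ with $x'\in M_z$ and $b(x')$ arbitrarily large. Let $N'$ be the dimension of the space of sections near such a point, and let $\mathcal{C}_0$ be the cone of $\gamma$ alone. Near the point, $\varpi^*\mathcal{A}$ is the direct image of the $!$-restriction of $\mathcal{C}_0$ to $\Sigma$. If $\mathcal{H}^s(\mathcal{A})$ has support of codimension $c'\ge\rho/3$ among jets, then its pullback to the stratum has support of dimension $N'-m-c'$. Step 1 gives $s\le m+c'+u$, so $2m+2c'-s\ge m+\rho/3-u$.

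The Verdier dual of $\mathcal{C}_0[2N'](N')$ is the fiber of the restriction map from the derived direct image of $\Ql$ on $M$ to that of $\Ql$ on $\mathcal{P}_w$. In degree zero, the stalk of the source at a point of $\tZ$ consists of the functions on the points of $Y_z$ above it. Over $\Sigma$, each of these points lies in the closure of the image of $\mathcal{P}_w$, by Lemma \ref{lem:mbb}. So the restriction map is injective in degree zero, and the dual complex has stalks in degrees $\ge1$ along $\Sigma$. This property is preserved by finite direct image and by $!$-restriction. Dualizing back gives $s+2(N'-m-c')\le2N'-1$, that is, $2m+2c'-s\ge1$. This proves the claim.

Since $m$ and $n$ are $O(c)$ and $A_1\gg A_0$, we have
\[
e+2-m\ge A_1(i-c+1)+A_0(\deg D+n).
\]
By $(*)$ and induction, no stratum contributes in degrees $j\le i$. So $\gamma$ is surjective on $\mathsf{R}_i$.

\emph{Step 4: conclusion.} We have a decomposition $\sH_j(\mathcal{P}_w)=\iota\sH_j(M)\oplus\mathsf{K}_j$ compatible with $\sigma$, where $\mathsf{K}_j=\ker\mathrm{pr}$. The groups $\mathsf{K}_j$ are those of $M$ with coefficients in the fiber of the trace map of $A_w\to\X_w$, and this complex has gain one. By $(*)$, the map $\sigma$ is injective on $\mathsf{K}_{i-1}$ and surjective on $\mathsf{K}_i$.

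Let $a\in\sH_{i-1}(M(e+2))$ satisfy $\sigma a=0$. By surjectivity on $\mathsf{R}_i$, we can write $a=\gamma(\iota a_1+a_2)$ with $a_2\in\mathsf{K}_{i-1}$ and $\sigma a_1=\sigma a_2=0$. Then $a_2=0$, and $a=\gamma\iota a_1=\sigma a_1=0$. So $\sigma$ is injective on $\sH_{i-1}(M(e+2))$, and hence on $\sH_{i-1}(\mathcal{P}_w(e+2))$.

It follows that $\mathsf{R}_i^{\mathcal{P}}(e+2)$ is the cokernel of $\sigma$ in degree $i$, and so is spanned by the image of $\iota$. As $\gamma\iota=\sigma$, the surjection $\mathsf{R}_i^{\mathcal{P}}(e+2)\to\mathsf{R}_i(e+4)$ is zero. Thus $\mathsf{R}_i(e+4)=0$, which completes the induction.
\end{proof}

\section{From chords and tangents to the homology of quasi-sections}\label{sec:chord}

The goal of this section is Proposition \ref{prop:chord}. We use repeatedly that for a finite normal cover of a normal variety, with normal function field extension, the homology of the base is the space of Galois coinvariants of the homology of the cover.

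\begin{proof}[Proof of Proposition \ref{prop:chord}]
Let $Z_z$ be the space of quasi-sections with no base point on $D$ and with jet $z$. A map from a normal irreducible variety $S$ to $Z_z$ has a \emph{lift}, by which we mean a map from a finite cover of $S$ to some $Y_z(e)$ with the same primitive part at the generic point. Indeed, the generic factorization $gx'$ extends over $S$, because multiplication of forms is a finite map. Adding many conics to $x'$ at constant general places gives a point of $Y_z$ by Lemma \ref{lem:depth}, and $Y_z\to Z_z$ is finite.

Also, a rational map $X^n\dashrightarrow X$ whose model is regular at jets $z_1,\dots,z_n$, with value $z'\in J_D$, is given by forms that do not all vanish there. So it induces a morphism $\prod Z_{z_j}\to Z_{z'}$.

\emph{Step 1: $\bH_0(z)=\Ql$.} First let $z$ lie on no line. The components of $Y_z(e)$ and of $\overline{Y}_z(e)$ correspond, by normality. By Lemma \ref{lem:unique}(ii), every section of $\X$, over any algebraically closed extension of $k$, determines an element of $\varinjlim\pi_0(\overline{Y}_z(e))$, and every element arises in this way. Taking primitive parts, we get a function on $Z(e)$. It is invariant under specialization because $\overline{Y}_z$ is proper. Now $Z(e)$ is cut out by $3e+h+1$ equations in $\PP^{4e+3}$, so it is connected for large $e$. Any two sections are primitive parts of points of the same $Z(e)$, and the claim follows.

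For arbitrary $z$, take a section $x_1$ with general jet. The involution $x\mapsto x_1\circ x$ carries $z$ to a jet $z'$ on no line. The images of two sections with jet $z$ are primitive parts of points on one component of some $Y_{z'}(e)$. Apply the involution to that component, lift, and use Lemma \ref{lem:unique}(i).

\emph{Step 2: classes coming from teeth.} Let $\beta$ be a conic or twisted cubic class, and let $c\in H_1(\tC^\circ)$. Then $\kappa_\beta$ defines an operator $\kappa_\beta(c)$ of degree one on $\bH_*(z)$. These operators anticommute, and $\kappa_{g\beta}(gc)=\kappa_\beta(c)$ for $g\in W$.

If $\sum\beta_j=\sum\beta'_j$, then the two ways of adding these teeth at one moving place agree after adding the same further teeth, by Lemma \ref{lem:unique}(i). Hence $\sum\kappa_{\beta_j}(c)=\sum\kappa_{\beta'_j}(c)$. Such classes generate $\Lambda$, so acting on $1\in\bH_0(z)$ gives a canonical map
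\begin{equation}\label{eq:standard}
\textstyle\bigwedge^*V_D\longrightarrow\bH_*(z),\qquad V_D=(H_1(\tC^\circ)\otimes\Lambda)_W=H^1_c(C\setminus D,\Lambda\otimes\Ql)(1).
\end{equation}

This map is injective. For each conic class $Q$, choose a member of the pencil over $k(\tC)$ whose closure misses $z$ at all points over $D$. This is possible because the pencil has no base point on the smooth locus of a fiber. Intersection with this member defines a map $Y_z(e)\to\Sym\tC^\circ$, just as for the root divisor. Compose it with the map to the generalized Jacobian, whose homology is $\bigwedge^*H_1(\tC^\circ)$. Under it, $\kappa_\beta(c)$ becomes multiplication by $\sum_{g\in W}(Q\cdot g\beta)\,gc$. The classes $Q$ span $\Lambda\otimes\mathbb{Q}$, so together these maps embed $V_D$ in a sum of copies of $H_1(\tC^\circ)$. Injectivity follows by taking exterior powers.

\emph{Step 3: functoriality of the cokernel.} We prove by induction on $i\ge1$, for all $z\in J_D$ at once, that the cokernel $\mathsf{E}_z$ of \eqref{eq:standard} in degree $i$ is zero.

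By induction and the K\"unneth formula, adding teeth at moving places to a map $S\to Y_z$ does not change the induced map $H_i(S)\to\mathsf{E}_z$. Now take two lifts of a map $f\colon S\to Z_z$. On a common finite cover, their generic base points define maps to $\tC^\circ$. By Lemma \ref{lem:unique}(i) at the generic point, the lifts agree after adding teeth. So we obtain a well-defined map
\[
[f]\colon H_i(S)\to\mathsf{E}_z .
\]
It is natural in $S$ and depends only on the generic primitive part of $f$. It vanishes if that primitive part is constant.

Let $\phi\colon X^n\dashrightarrow X$ be regular at $(z_1,\dots,z_n)$ with value $z'$. Applying the above to the components of $\prod Y_{z_j}(e_j)$ gives a map from the degree $i$ part of $\bigotimes\bH_*(z_j)$ to $\mathsf{E}_{z'}$. It kills products of classes in the image of \eqref{eq:standard}, since these come from families with constant primitive part. By induction, it therefore factors through a linear map
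\[
\phi_*\colon\mathsf{E}_{z_1}\oplus\dots\oplus\mathsf{E}_{z_n}\to\mathsf{E}_{z'},\qquad[\phi(f_1,\dots,f_n)]=\phi_*([f_1],\dots,[f_n]).
\]
These maps respect composition. They are also constant when $\phi$ varies in a connected algebraic family with fixed source and target jets.

\emph{Step 4: chords.} Call two jets \emph{transverse} if in every fiber over $D$ they span a line meeting the surface in three distinct smooth points. For such $a,b$, put $c=a\circ b$. Write the map induced by $\circ$ as
\[
(u,u')\longmapsto-T_{ac}u-T_{bc}u',\qquad T_{ac}\colon\mathsf{E}_a\to\mathsf{E}_c .
\]
The identity $x\circ(x\circ y)=y$ gives $T_{cb}T_{bc}=1$ and $T_{ab}=T_{cb}T_{ac}$.

Now let $a,b,c$ be any pairwise transverse jets. Up to sign, $T_{ca}T_{bc}T_{ab}$ is induced by a product of three involutions $x\mapsto x_j\circ x$, and this product fixes $a$. As $b$ and $c$ vary, the sections $x_j$ can be chosen to vary algebraically, \'etale locally, by Lemma \ref{lem:basic}(ii). The pairs $(b,c)$ form an irreducible variety, so $T_{ca}T_{bc}T_{ab}$ is constant. It equals $1$ for collinear triples, and hence always.

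Thus the maps $T$ identify all the $\mathsf{E}_z$ with one space $\mathsf{E}$. Composing with involutions in the same way shows that $\phi_*\colon\mathsf{E}^n\to\mathsf{E}$ is constant in connected families even when the jets vary. In particular, $\circ$ induces $(u,u')\mapsto-u-u'$ wherever it is regular with value in $J_D$.

\emph{Step 5: tangents.} Choose a rational coordinate $s$ on the tangent directions of $X$. Let $\phi(x,s)$ be the residual point on the tangent line at $x$ with direction $s$. For general $s$, the map $\phi(\cdot,s)$ induces an endomorphism $\alpha$ of $\mathsf{E}$ that does not depend on $s$. The same endomorphism is induced if $s$ is a rational function of $x$, since a straight line homotopy joins it to an element of $k(t)$ with the same jet.

The points $\phi(x,s)$ sweep out the tangent plane section at $x$. So for general $s_1,s_2$ there is a rational function $s_3$ with
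\[
\phi(x,s_1)\circ\phi(x,s_2)=\phi(x,s_3(x)),\qquad\text{and also}\qquad x\circ\phi(x,s_1)=x .
\]
All these maps are regular at general jets, including on the nodal fibers. The first identity gives $-2\alpha=\alpha$, and the second gives $-1-\alpha=1$. So $6$ annihilates the $\Ql$-vector space $\mathsf{E}$, and $\mathsf{E}=0$.
\end{proof}

\section{From quasi-sections to Peyre's constant}\label{sec:euler}

It remains to deduce Proposition \ref{prop:euler}. At the distinguished place of $D$, choose a smooth conic through $z$ defined over the residue field. Gluing all of its conjugates at once, with a common smoothing parameter, is a construction over $\F_q$. On $\sH_*(M_z)$ it is a product of maps $\sigma$, so it is bijective in the range of Proposition \ref{prop:stab}. Limits over $e$ in this section are taken along this map, starting from any large degree.

Let $Y_z^m(e)\subset Y_z(e)$ be the open set where $\deg g\le m$ and $\fr\ge n_0$. Here $n_0$ is independent of $e$, and is so large that Lemma \ref{lem:chart} gives smoothness for all the charts and jets under consideration. Increasing $n_0$ removes a set whose codimension tends to infinity with $e$. By Lemma \ref{lem:depth}, this does not affect the limits below.

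Gluing extends to $Y^m_z$. Allow base points away from the tail in the family of Section \ref{sec:stab}, and normalize the closure of the locus of sections. The tail is free, so the proofs of Lemma \ref{lem:chart} and of the semicontinuity of $\fr$ apply unchanged. Thus the family is smooth over the product of its base with the $\B_v$. Its relative dualizing complex therefore commutes with base change, and specialization defines $\sigma$ on $H_*(Y_z^m)$.

\begin{lem}\label{lem:limit}
The natural map $\varinjlim_m\varinjlim_eH_j(Y_z^m(e))\to\bH_j(z)$ is bijective.
\end{lem}

\begin{proof}
Let $S$ map to $Y_z$. The open set $\{x(v)\in U_v\}$ in $S\times\tC$ contains $S\times\{r\}$. So specialization from $r$ to the generic place $w$ gives a map $H_j(S)\to H_j(S\cap\{x(w)\in U_w\})$. It is natural in $S$ and splits the inclusion. Let $\kappa'$ be this map followed by adding a conic at $w$.

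On $H_j(Y_z)$ we have $\kappa'=\kappa_Q$. As maps from $H_j(Y_z^m)$ to $H_j(Y_z^{m+2})$ we have $\sigma=\kappa'$, because $\sigma=\gamma\iota$ and the family defining $\gamma$ maps to $Y_z^{m+2}$. In particular, the map in the statement is defined.

Fix $e$ and $m\ge e$. Iterating $\kappa'$ adds smooth conics at distinct places. By Lemma \ref{lem:depth}, there is a number $d$, independent of $n$, with the following property for large $n$. The open set $O\subset Y_z(e+2n)$ on which $\omega\in\pD^{\le-N+d}$ contains every point with $\deg g\le m+2$ apart from smooth conics. So $\kappa'^{\,n}$ factors through a map $H_j(Y_z(e))\to H_j(O)$. Replacing one $\sigma$ at a time by $\kappa'$ shows that this map agrees with $\sigma^n$ on $H_j(Y_z^m(e))$.

By \eqref{eq:bad}, for $m'$ large and then $n$ large, the complement of $Y_z^{m'}$ has codimension greater than $j+d+1$. Then $H_j(O\cap Y_z^{m'})\cong H_j(O)$. We have thus produced a map $H_j(Y_z(e))\to H_j(Y_z^{m'}(e+2n))$ compatible with both systems, which proves the lemma.
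\end{proof}

We now remove the base points by a sieve of the kind used in \cite{Vas,DLTT}. Normality of $Y_z$ is what makes it converge.

\begin{proof}[Proof of Proposition \ref{prop:euler}]
Consider the finite map to $Y=Y_z^m(e)$ whose fibers are the ordered $a$-tuples of base points, and let $\mathcal{S}_a$ be the sign part of the direct image of $\Ql$. Its stalk is the $a$-th exterior power of the space of functions on the base points. So $\mathcal{S}_0\to\mathcal{S}_1\to\cdots$ resolves the constant sheaf on the locus of sections, extended by zero. Put
\[
\mathsf{T}_n=R\Gamma_c\bigl(Y,\ \omega\otimes[\mathcal{S}_0\to\dots\to\mathcal{S}_n]\bigr).
\]
The truncation error is a sheaf in degree $n$, supported where there are more than $n$ base points.

On a normal variety, the local cohomology of $\Ql$ along a nowhere dense closed set vanishes in degrees $0$ and $1$. Dually, at the generic point of such a subvariety $V$, the complex $\omega$ lies in degrees at most $-2\dim V-2$. Apply this to each $\B_v$, and use Lemma \ref{lem:chart} and the K\"unneth formula. If a subvariety $V\subset Y$ has $a$ base points generically, we find that $\omega$ lies in degrees at most $-2\dim V-2a$ at its generic point. So the error contributes only in degrees at most $n-2(n+1)$. For $e$ large, this gives
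\begin{equation}\label{eq:trunc}
H^{-j}(\mathsf{T}_n)=\sH_j(M_z(e))\qquad\text{for }j\le n .
\end{equation}

Gluing does not affect the base points, so it acts on this whole construction. Pass to the limit in $e$ and then in $m$. At each marked place, resolve the constant sheaf on $\{x(v)=0\}$ by the constant sheaves on $\{x(v)\ne0\}$ and on $Y$. Then $\mathsf{T}_n$ is built from isotypic parts of complexes $R\Gamma_c(S_{a,b},\mathcal{H})[-b]$ with $a+b\le n$. Here $S_{a,b}$ parametrizes $a+b$ distinct places outside $D$, together with a point in the fiber over each of the first $a$ places. Let $E'$ be the sum of those $a$ places, and let $z'$ be the resulting jet along $D+E'$. By Lemmas \ref{lem:chart} and \ref{lem:limit} and Proposition \ref{prop:chord}, the stalk of $\mathcal{H}$ in degree $-j-4a$ is
\[
\bH_j(z')(2a)=\bigl(\textstyle\bigwedge^jV_{D+E'}\bigr)(2a).
\]

These limit sheaves are constructible. Indeed, a section with jet $z'$ spreads out over an \'etale neighborhood in $S_{a,b}$, and adding $j$ moving teeth to it gives classes that span every nearby stalk. So one term of the direct system surjects onto the limit.

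Since $V_{D+E'}$ has weights at most $-1$, Deligne's theorem \cite{Del} shows that $H^{-j}(\mathsf{T}_n)$ has weights at most $-j$. We have $\det(1-\Fr\mid V_{D+E'})=L_D^*\prod_{v\in E'}\lambda_v$. So the trace formula gives, with $E$ running over reduced divisors on $C\setminus D$,
\begin{equation}\label{eq:trace}
\operatorname{tr}(\Fr\mid\mathsf{T}_n)=\sum_{\deg E\le n}\mu(E)\sum_{E'\le E}\mu(E')\,L_D^*\prod_{v\in E'}\lambda_v\tau_v=L_D^*\sum_{\deg E\le n}\ \prod_{v\in E}(\lambda_v\tau_v-1).
\end{equation}
The same formula holds over each finite extension of $\F_q$. As $\lambda_v\tau_v-1=O(q_v^{-2})$, the right side differs from the full Euler product by $O_{F,D}(B_1^nq^{-n/2})$. Here and below the $B_i$ are absolute constants. It remains to bound the number of Frobenius eigenvalues on the two sides of \eqref{eq:trunc}.

First, $\lambda_v\tau_v-1$ is the character of a fixed virtual representation $\alpha$ of $W\times\mathbb{G}_m$. Write $1+\alpha T=\prod_{s\ge1}\sum_j\Sym^j(\alpha_s)T^{sj}$. In terms of Adams operations,
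\[
s\alpha_s=-\sum_{d\mid s}\mu(d)\,\psi^d(-\alpha)^{s/d},
\]
so $\alpha_s$ is a difference of representations of dimension at most $B_2^s$. We have
\[
\prod_{v\notin D}\bigl(1+(\lambda_v\tau_v-1)T^{\deg v}\bigr)=\prod_{s\ge1}L_D(T^s,\alpha_s).
\]
By tameness, $L_D(T,\alpha_s)$ has $O_D(B_2^s)$ zeros and poles. Expanding the product shows that, after cancellation, the virtual Frobenius module $\mathsf{T}_n$ has $O_D(B_3^n)$ eigenvalues.

Second, the total Betti number of $M_z(e)$ is $O_D(B_4^e)$. To see this, take the cone over $M_z(e)$, and adjoin forms $u_i,u_i'$ of degree $e$ with $\sum u_ix_i=t_0^{2e}$ and $\sum u_i'x_i=t_1^{2e}$. The result is an affine bundle over the cone. It is defined by $O_D(e)$ equations $f_i$ of degree at most three in $O(e)$ variables, with an absolute coefficient of $e$. Up to a shift and twist, its compactly supported cohomology is that of the Artin--Schreier sheaf of $\sum y_if_i$ on affine space. For a polynomial of degree $d$ in $s$ variables, that cohomology has dimension at most $B(d)^s$ by \cite[Theorem 12]{Katz}. The Gysin sequence transfers the bound to $M_z(e)$.

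Finally, let $e$ be large and take $n=\lfloor e/2A\rfloor$. By Proposition \ref{prop:stab} and \eqref{eq:trunc}, the Frobenius modules $\sH_j(M_z(e))$ and $H^{-j}(\mathsf{T}_n)$ agree for $j\le n$. For $j>n$, all eigenvalues on either side have absolute value at most $q^{-n/2}$. So the two alternating traces differ by $O_D(B_5^eq^{-n/2})$. The first trace is $q^{-N}\#M_z(e)(\F_q)$, and the second is \eqref{eq:trace}. This proves the proposition with $\eta=1/4A$.
\end{proof}

\end{document}
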